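\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thma}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thmas}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Kk}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Ao}{A_\circ}
\newcommand{\Eo}{E_\circ}
\newcommand{\uo}{u_\circ}
\newcommand{\Po}{P_\circ}
\newcommand{\Wo}{W_\circ}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\Es}{Es}
\DeclareMathOperator{\LE}{LE}
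\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Rigidity of the exponent $5/4$]{Loop-erased walks in rough planar media\\ and rigidity of the exponent $5/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{loop-erased random walk, growth exponent, universality, Tutte embedding, twisted Laplacian, Carleson measures}
\subjclass[2020]{Primary 60G50; Secondary 82B41, 42B37, 35B27}

\begin{abstract}
We prove that the growth exponent $5/4$ of the planar loop-erased random walk is unchanged by every sufficiently small perturbation of the conductances of $\ZZ^2$. More precisely, if all conductances lie in $[1-\eps_0,1+\eps_0]$, then the loop-erased crossing of a square of size $n$ has expected length comparable to $n^{5/4}$, and the escape probability is comparable to $n^{-3/4}$ at most points. No stationarity, periodicity or regularity is assumed. Thus the walk need not have a scaling limit, and its subsequential limits need not be conformally invariant in any coordinates. In contrast, we show that arbitrarily small perturbations can change the escape exponent at a given point.
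\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Motivation and informal overview of the main results}
Kenyon~\cite{Ken00} proved that a loop-erased random walk on $\ZZ^2$ needs $n^{5/4+o(1)}$ steps on average to travel distance~$n$. Masson~\cite{Mas09} extended this to other planar lattices, using the convergence to $\mathrm{SLE}_2$ established in~\cite{LSW04}. On $\ZZ^2$, Lawler~\cite{Law14} determined the probability of using a given edge up to constants, and Bene\v s, Lawler and Viklund~\cite{BLV16} found its asymptotics. These results concern walks that converge to Brownian motion, and the value of the exponent comes from conformal invariance.

On irregular graphs the scaling limit is not universal. Yadin and Yehudayoff~\cite{YY11} showed that it is still $\mathrm{SLE}_2$ if the walk converges to Brownian motion, but this is a special situation. Basok, Chelkak, Laslier and Russkikh~\cite{BCLR}, building on~\cite{CLR23}, proved that harmonic functions on uniformly elliptic Tutte embeddings converge to solutions of the linearized Monge--Amp\`ere equation of a convex potential $\varphi$. They also proved that this equation becomes the Laplace equation in some coordinates only if $\det D^2\varphi$ is constant. There is therefore an infinite-dimensional family of scaling limits, and one would like to know whether lattice models keep their critical exponents across this family.

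In this paper we answer this question for the loop-erased walk on $\ZZ^2$ with \emph{arbitrary} conductances close to~$1$. A perturbation of size $\eps$ acts at each of the $\log n$ scales, so one might expect the exponents to move by an amount of order $\eps$. At a given point this is what happens (Theorem~\ref{thma:point}). However, no choice of conductances can produce this effect at many points simultaneously. The escape exponent equals $3/4$ in every $L^p$ average with $|p|\le\eps_0/\eps$ (Theorem~\ref{thma:escape}), and the expected length is of order $n^{5/4}$, without logarithmic corrections (Theorem~\ref{thma:length}). To the best of our knowledge, the exponent had not been determined before for any open set of conductances.

\subsection{Escape probabilities and loop-erased crossings}
Let $c=(c_e)$ be positive conductances on the edges of $\ZZ^2$, and put $\pi(x)=\sum_{e\ni x}c_e$. The random walk jumps from $x$ to $y$ with probability $c_{xy}/\pi(x)$. We write $|x|$ for the maximum norm, $\Lambda_n=\{x\in\ZZ^2:|x|<n\}$, and $\partial\Lambda_n$ for the outer vertex boundary. Let $X,X'$ be independent walks started at $x$ and stopped on $\partial\Lambda_n$, and let $\LE$ denote chronological loop erasure. The \emph{escape probability} is
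\[
\Es_n(x)=\PP\big[\,X'\text{ does not visit }\LE(X)\text{ after time }0\,\big].
\]
An \emph{excursion} is a path whose endpoints lie on $\partial\Lambda_n$ and whose other vertices, of which there is at least one, lie in $\Lambda_n$. Its weight is the product of $c_e$ over its steps divided by the product of $\pi(x)$ over its inner visits. The \emph{loop-erased crossing} $\gamma_n$ is the loop erasure of an excursion from the left side of $\Lambda_n$ to the right side, sampled proportionally to its weight. We denote by $|\gamma_n|$ its number of edges.

\subsection{Main results}
In the following statements $\eps_0>0$ and $C$ are absolute constants.

\begin{thma}\label{thma:escape}
Let $0<\eps\le\eps_0$ and assume that $|c_e-1|\le\eps$ for all $e$. Then, for all $n\ge2$ and all real $p$ with $|p|\le\eps_0/\eps$,
\[
\frac1{n^2}\sum_{x\in\Lambda_{n/2}}\big(n^{3/4}\Es_n(x)\big)^p\ \le\ C^{1+|p|}.
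\]
In particular, for $\lambda\ge1$ the proportion of points $x\in\Lambda_{n/2}$ with $n^{3/4}\Es_n(x)\notin[(C\lambda)^{-1},C\lambda]$ is $O(\lambda^{-\eps_0/\eps})$.
\end{thma}

\begin{thma}\label{thma:length}
If $|c_e-1|\le\eps_0$ for all $e$, then $C^{-1}n^{5/4}\le\EE|\gamma_n|\le Cn^{5/4}$ for all $n\ge2$.
\end{thma}

The next result shows that Theorem~\ref{thma:escape} has no pointwise version, and that the range of $p$ in it is optimal up to a constant factor.

\begin{thma}\label{thma:point}
Let $|\eps|\le\eps_0$. Give the horizontal edge $(x,x+e_1)$, $x\neq0$, the conductance $1+\eps\cos(2\arg x)$, and give all other edges conductance $1$. Then, as $n\to\infty$,
\[
\frac{\log\Es_n(0)}{\log n}\ =\ -\frac34+\frac{3\eps}{16}+O(\eps^2)+o(1).
\]
\end{thma}

\begin{rem}
(i) Since the constants are absolute, the conductances may depend on $n$. For instance, one can take $c_{xy}=\sigma((x+y)/2n)$ for any function $\sigma$ close to~$1$. If $\sigma$ is smooth, the limiting operator $\dv(\sigma\nabla)$ corresponds in harmonic coordinates to a potential with $\det D^2\varphi=\sigma^2$. By~\cite[Theorem~4]{BCLR}, it is not equivalent to the Laplacian unless $\sigma$ is constant. The theorems also apply to every realization of a random environment with values close to $1$, whatever its correlations.

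(ii) The smallness of $\eps_0$ is used throughout. We do not know whether Theorem~\ref{thma:length} holds for all uniformly elliptic conductances, and we do not treat graphs other than $\ZZ^2$.
\end{rem}

\subsection{Smoothing the Tutte embedding}
The starting point is the formula of~\cite{Ken00,Law14,BLV16} that expresses the probability of using an edge near $z$ through a Laplacian twisted around $z$. We regard the logarithm of this expression as a function $F(A;z)$ of a matrix-valued coefficient field $A$, and remove the oscillations of $A$ one scale at a time. Mollifying $A$ itself would change the behavior of the walk at all larger scales. Instead, we mollify the Tutte embeddings of the network and of its dual, and read off new coefficients from them. We show that the step at scale $2^k$ changes $F$ by
\[
\dv V_k(z)+O(b_k(z)^2),\qquad |V_k|=O(2^kb_k),
\]
up to a summable error. Here $b_k(z)$ measures how far the embeddings are from being affine near $z$ at this scale. The $b_k^2$ satisfy a Carleson condition, and the John--Nirenberg inequality~\cite{JN61} then controls exponential moments of $F$.

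Several ingredients are classical. The description of a medium through weak limits of fields and fluxes is due to Murat and Tartar~\cite{MT97}, and it parallels the role of the Maxwell--Cremona potential in~\cite{BCLR}. Regularity theory in harmonic coordinates goes back to~\cite{AL87}; see also~\cite{GNO20}. Our estimate of $F$ can be compared with Reimann's theorem~\cite{Rei74} that the logarithm of the Jacobian of a quasiconformal map has bounded mean oscillation.

\subsection{Organization of the paper}
In Section~\ref{sec:det} we define $F$ and state the key estimate, Theorem~\ref{thmas:F}. Section~\ref{sec:var} studies the first variation of $F$, and Section~\ref{sec:smooth} constructs the smoothing. We prove Theorem~\ref{thmas:F} in Section~\ref{sec:exp} and deduce Theorems~\ref{thma:escape}--\ref{thma:point} in Section~\ref{sec:proofs}.

\section{Twisted Laplacian determinants}\label{sec:det}

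The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ hide absolute constants. We write $B(x,R)=\{y\in\ZZ^2:|y-x|\le R\}$, and $\lambda B$ for the concentric dilation of a square $B$. The average of $f$ over $B$ is $\avg f_B$, and $\|f\|_B=\avg{|f|^2}_B^{1/2}$ is the \emph{normalized} $\ell^2$ norm. For operators on $\ell^2$, the operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_\HS$. We put $\Lambda=\Lambda_n$ and assume that $n$ exceeds a large absolute constant, since otherwise there is nothing to prove.

\subsection{Determinantal formula}
By symmetry it suffices to consider horizontal edges $e=(z,z+e_1)$. The face below $e$ is called the \emph{marked face}. Put $s(x)=-1$ if $x=z-me_2$ for some $m\ge1$, and $s(x)=1$ otherwise. The edges $(x,x+e_1)$ with $s(x)=-1$ form the \emph{cut}. Let $\nabla$ be the forward gradient and
\[
\nabla_zu(x)=\big(s(x)u(x+e_1)-u(x),\ u(x+e_2)-u(x)\big).
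\]
Adjoints are denoted by $\nabla^*$ and $\nabla_z^*$. Functions to which we apply $\nabla_z$ are called \emph{spinors}; they are the odd functions on the double cover branching at the marked face. On a square that does not contain this face there is a \emph{gauge} $t=\pm1$ such that $\nabla_z(tu)=t\nabla u$. On an annulus of radius and width $\asymp R$ around the face, spinors satisfy the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
\|u\|_{\ell^2}\lesssim R\,\|\nabla_zu\|_{\ell^2}.
\end{equation}

Conductances correspond to the matrix field $A^c(x)=\mathrm{diag}(c_{x,x+e_1},c_{x,x+e_2})$. Let $\Delta=\nabla^*A^c\nabla$ and $\Delta^z=\nabla_z^*A^c\nabla_z$, and put $\tau=\det\Delta^z_\Lambda/\det\Delta_\Lambda$, where the subscript denotes a principal submatrix. For $g:\partial\Lambda\to\RR$, let $w(g)=(u(z),u(z+e_1))$, where $\Delta^zu=0$ in $\Lambda$ and $u=g$ on $\partial\Lambda$. Let $N_e(a,b)$ be the total weight of the excursions from $a$ to $b$ whose loop erasure contains $e$. The following identity is the one used in~\cite{Law14,BLV16}. We recall why it holds for all conductances.

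\begin{lemma}\label{lem:formula}
We have $N_e(a,b)=\pm c_e\tau\,w(\one_a)\wedge w(\one_b)$. The sign depends only on the order of $a$ and $b$ along $\partial\Lambda$, read from the cut.
\end{lemma}
\begin{proof}
The excursions with loop erasure $\gamma$ have total weight
\begin{equation}\label{eq:weight}
\textstyle\prod_{e'\in\gamma}c_{e'}\cdot\det\Delta_{\Lambda\smallsetminus\gamma}/\det\Delta_\Lambda .
\end{equation}
By Fomin's identity~\cite{Fom01}, $\det\Delta_\Lambda^z\cdot w(\one_a)\wedge w(\one_b)$ is a sum over pairs of disjoint simple paths joining $\{a,b\}$ to the endpoints of $e$. Together with $e$, such a pair forms a simple path $\gamma$ from $a$ to $b$. Its contribution is $c_e^{-1}\prod_{e'\in\gamma}c_{e'}\cdot\det\Delta^z_{\Lambda\smallsetminus\gamma}$ times two signs. The first records the direction in which $\gamma$ traverses $e$, that is, the side of $\gamma$ on which the marked face lies. The second is the parity of the number of cut edges in $\gamma$, which records whether the marked face and the end of the cut lie on the same side. Their product therefore depends only on the order of $a$ and $b$. Finally, no cycle of $\Lambda\smallsetminus\gamma$ surrounds the marked face, so $\det\Delta^z_{\Lambda\smallsetminus\gamma}=\det\Delta_{\Lambda\smallsetminus\gamma}$.
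\end{proof}

Fix finitely many nonnegative Lipschitz functions on $\RR^2$ that sum to $1$ on $\partial[-1,1]^2$. Each is supported in a square of side $1/10$ centered on this boundary and is positive at the center. Their dilations by $n$ are the \emph{bumps} $g_i$. Two bumps are \emph{separated} if their closed squares are disjoint. Let $\hat g_i$ be $g_i$ multiplied by a gauge on its square, and put
\[
\textstyle N_e^{ij}=\sum_{a,b}g_i(a)g_j(b)N_e(a,b),\qquad N_e=\sum_{a,b}N_e(a,b)=\sum_{i,j}N_e^{ij}.
\]
For separated bumps Lemma~\ref{lem:formula} gives
\begin{equation}\label{eq:Nij}
N_e^{ij}=c_e\tau\,|w(\hat g_i)\wedge w(\hat g_j)|.
\end{equation}

\begin{lemma}\label{lem:plucker}
We have $\max N_e^{ij}\le N_e\lesssim(\max N_e^{ij})^2/\min N_e^{ij}$, where the extrema are taken over separated pairs.
\end{lemma}
\begin{proof}
Given any $i,j$, choose $g_k,g_l$ separated from each other and from $g_i,g_j$. Apply the Pl\"ucker relation to the vectors $w(\one_a),w(\one_b),w(\hat g_k),w(\hat g_l)\in\RR^2$, take absolute values, and sum against $g_i(a)g_j(b)$. This gives $N_e^{ij}N_e^{kl}\le N_e^{ik}N_e^{jl}+N_e^{il}N_e^{jk}$.
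\end{proof}

The value of the exponent enters only through the following result~\cite[Theorem~1.1]{BLV16}. Let $c\equiv1$ and consider a finite simply connected domain of conformal radius $\rho$ seen from $e$. The loop-erased excursion from $a$ to $b$ uses $e$ with probability $\mathrm{const}\cdot\rho^{-3/4}(\sin^3\vartheta+o(1))$ as $\rho\to\infty$, uniformly in $a,b$ and the domain, where $\vartheta/\pi$ is the harmonic measure of the arc $ab$. The excursions between separated bumps have total weight $\asymp1$. Hence, for separated pairs,
\begin{equation}\label{eq:base}
N_e^{ij}\big|_{c\equiv1}\ \asymp\ n^{-3/4},\qquad z\in\Lambda_{0.6n}.
\end{equation}

\subsection{Weighted estimates}
From now until Section~\ref{sec:proofs} we fix separated bumps $g_1,g_2$ and assume that $z\in\Lambda_{0.6n}$. A field $A$ of complex $2\times2$ matrices, not necessarily symmetric, is \emph{admissible} if $\sup|A-I|\le\eps_1$, where $\eps_1$ is a small absolute constant. We will have $\eps_0\ll\eps_1$. Let
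\[
\mathcal U^z=\big\{u\in\ell^2(\Lambda)+\mathrm{span}(\hat g_1,\hat g_2):\ u(z)=u(z+e_1)=0\big\}.
\]
This space has dimension $|\Lambda|$. For a vector field $f$ define
\begin{align*}
Y_Af&=\nabla u,&&\text{where $u\in\ell^2(\Lambda)$ and $\nabla^*(A\nabla u-f)=0$ in $\Lambda$},\\
Y^z_Af&=\nabla_zu,&&\text{where $u\in\mathcal U^z$ and $\nabla_z^*(A\nabla_zu-f)=0$ in $\Lambda$}.
\end{align*}
For dyadic $R$ let $\Aa_R=\{x:R\le1+|x-z|<2R\}$, and let $\one_R$ be its indicator. Sums over $R$ and $R'$ always run over dyadic numbers $\lesssim n$.

\begin{prop}\label{prop:weighted}
For admissible $A$ both operators are well defined, and each of them satisfies
\begin{equation}\label{eq:block}
\|\one_RY\one_{R'}\|\ \lesssim\ \min\{(R/R')^{0.55},(R/R')^{0.95}\}.
\end{equation}
\end{prop}

We first prove a Liouville theorem. The reduction to slit planes is as in~\cite{CHI15}.

\begin{lemma}\label{lem:liouville}
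Let $\nabla_z^*\nabla_zu=0$ on $\ZZ^2$ and $u(x)=O(|x|^\beta)$ for some $\beta<1$. If $u(z)=u(z+e_1)=0$, then $u=0$.
\end{lemma}
\begin{proof}
Let $L=\{p+md:m\ge0\}$ be a diagonal half-line. Suppose that $h=O(|x|^\beta)$ vanishes on $L$ and is harmonic elsewhere. We claim that $h$ either vanishes identically or has no zeros off $L$. Gradient estimates, together with odd reflection on each side of $L$, give $\nabla h\to0$ at infinity. Hence $v(x)=h(x)-h(x+d)$ is bounded. It vanishes on $L$ and is harmonic off $L\cup\{p-d\}$, so $v(x)=h(p-d)\,\PP_x[\text{hit $p-d$ before $L$}]$. Since $h(x+md)\to0$ as $m\to\infty$, we have $h(x)=\sum_{m\ge0}v(x+md)$, and the claim follows.

Now take the diagonal through $z$ and the center of the marked face. This center splits it into half-lines $L_+\ni z$ and $L_-$. The reflection in the diagonal lifts to an involution of the double cover. Decomposing $u$ into even and odd parts gives $u=u_++u_-$, where $u_\pm$ vanishes on $L_\pm$. In a suitable gauge $u_\pm$ is a harmonic function on $\ZZ^2\smallsetminus L_\pm$. As $u_-(z)=u(z)=0$, the claim gives $u_-=0$. Then $u_+(z+e_1)=0$, so $u_+=0$.
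\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weighted}]
It suffices to bound the operators in the norms $\|f\|_{(\beta)}=\sup_RR^{-\beta}\|\one_Rf\|_{\ell^2}$ for $\beta=0.55$ and $\beta=0.95$. Since $Y_A=(1+Y_I(A-I))^{-1}Y_I$, and similarly for $Y_A^z$, we may take $A=I$ and real data. The operator $Y_I$ is an orthogonal projection. Interior gradient estimates and symmetry give $\|\one_RY_I\one_{R'}\|\lesssim\min(R/R',R'/R)$, which is enough.

The system defining $Y_I^z$ is square, so it suffices to prove an a priori estimate. If it fails, there are solutions with $n\to\infty$, $\|\nabla_zu\|_{(\beta)}=1$ and $\|f\|_{(\beta)}\to0$. Let $R$ attain the supremum in $\|\nabla_zu\|_{(\beta)}$. By~\eqref{eq:poincare} and compactness, the spinors $R^{-\beta}u(z+R\,\cdot)$ converge along a subsequence, locally in $L^2$ away from the origin. The limit $v$ is nonzero by the Caccioppoli inequality. It is harmonic in the limit of the rescaled domains, and $|v(x)|\lesssim|x|^\beta$. There are three cases.

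If $R$ stays bounded, we obtain a nonzero lattice spinor that contradicts Lemma~\ref{lem:liouville}. If $R\to\infty$ and $n/R\to\infty$, then $v$ is a harmonic spinor on the punctured plane. Its Fourier modes are homogeneous of degrees in $\frac12+\ZZ$, so $v=0$.

If $R\asymp n$, then $v$ is a harmonic spinor in a punctured square and equals $\alpha_1\hat g_1+\alpha_2\hat g_2$ on the boundary and outside. Map the square conformally to the unit disc, sending the puncture to $0$. As $\beta>\frac12$, all modes of degree at most $\frac12$ vanish, and hence $\sum_j\alpha_j\int\hat g_je^{-i\vartheta/2}d\vartheta=0$. The bumps are nonnegative and live on disjoint arcs. The arguments of the two integrals therefore lie, modulo $\pi$, in disjoint subintervals of an interval shorter than $\pi$. So $\alpha_1=\alpha_2=0$ and again $v=0$.
\end{proof}

\subsection{The functional $F$}
For admissible $A$ put
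\[
F(A;z)=\log\det\big(1+Y_I^z(A-I)\big)-\log\det\big(1+Y_I(A-I)\big).
\]
This function is holomorphic in $A$, with $F(I;z)=0$. The first determinant is the ratio of the determinants of the systems defining $Y^z_A$ and $Y^z_I$. For $A=A^c$, Schur's formula shows that the determinant of this system equals $\det\Delta^z_\Lambda\cdot w(\hat g_1)\wedge w(\hat g_2)$, up to a factor independent of $c$. By~\eqref{eq:Nij} and~\eqref{eq:base},
\begin{equation}\label{eq:NF}
N_e^{12}\ \asymp\ n^{-3/4}\exp F(A^c;z).
\end{equation}
The next three sections prove the following estimate.

\begin{thmas}\label{thmas:F}
There is an absolute constant $\kappa_0>0$ such that, if $|c_e-1|\le\eps\le\eps_0$ for all $e$, then
\[
\sum_{z\in\Lambda_{0.6n}}\exp\big(\kappa_0|F(A^c;z)|/\eps\big)\ \lesssim\ n^2.
\]
\end{thmas}

\section{The first variation of $F$}\label{sec:var}

View $Y_A$ and $Y^z_A$ as kernels with values in $2\times2$ matrices. Differentiation gives
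\begin{equation}\label{eq:DF}
DF(A)W=\sum\nolimits_x\tr\big(W(x)K_A(x)\big),\qquad K_A(x)=Y^z_A(x,x)-Y_A(x,x).
\end{equation}

\subsection{Harmonic functions and trace estimates}
A function $u$ is \emph{$A$-harmonic} if $\nabla^*A\nabla u=0$. We use the following standard facts. The Caccioppoli inequality holds for admissible $A$. For constant $A$ it applies to all differences of $u$, which yields interior estimates of every order. Next, suppose that $\nabla^*\nabla v=\nabla^*f$ in a square $B$, and let $\theta<\frac12$. Comparing $v$ with the harmonic function that has the same boundary values, we find a constant vector $q$ such that
\begin{equation}\label{eq:compare}
|q|\lesssim\|\nabla v\|_B,\qquad\|\nabla v-q\|_{\theta B}\lesssim\theta\,\|\nabla v-\avg{\nabla v}_B\|_B+\theta^{-1}\|f\|_B.
\end{equation}
Iterating this with a fixed small $\theta$ and $f=(I-A)\nabla v$, and taking $\eps_1$ small, we get for $A$-harmonic $v$
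\begin{equation}\label{eq:decay}
\|\nabla v\|_{B(x,r)}\lesssim(R/r)^{1/20}\|\nabla v\|_{B(x,R)},\qquad 1\le r\le R.
\end{equation}

\begin{lemma}\label{lem:trace}
Let $B'=\lambda B$ for a fixed $\lambda>1$. Let $P$ be an operator into vector fields on $B'$ whose range consists of gradients of $A$-harmonic functions.

\noindent(i) The trace norm of $\one_BP$ is $O(\|P\|)$. The same holds if the functions are $A$-harmonic only in $B'\cap\Lambda$ and their restrictions to $B'\smallsetminus\Lambda$ lie in a space of dimension at most two.

\noindent(ii) Let $\Po$ be a similar operator for an admissible field $\Ao$. Then the trace norm of $\one_B(P-\Po)$ is $O\big(\|P-\Po\|+\|\Po\|\max_{B'}|A-\Ao|\big)$.
\end{lemma}
\begin{proof}
(i) Divide $B'$ into $m^2$ nearly equal squares. If $u$ has mean zero on each of them, and vanishes off $\Lambda$ in the second situation, then the Caccioppoli and Poincar\'e inequalities give $\|\nabla u\|_B\lesssim m^{-1}\|\nabla u\|_{B'}$. So the restriction map on gradients has singular values $O(j^{-1/2})$. Factoring it through two intermediate squares improves this to $O(j^{-3/2})$, which is summable.

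(ii) On an intermediate square $B''$, replace each $\Ao$-harmonic function by the $A$-harmonic function with the same boundary values. On gradients this is an operator $1+S$ with $\|S\|\lesssim\max_{B'}|A-\Ao|$. On $B''$ write $P-\Po=(P-(1+S)\Po)+S\Po$. Apply (i) to the first term with the squares $B\subset B''$, and to $\Po$ with the squares $B''\subset B'$.
\end{proof}

Recall that the trace norm bounds both the Hilbert--Schmidt norm and the sum of the absolute values of the diagonal entries.

A \emph{Whitney square} of scale $R\ge10^4$ is a square $B=B(x,R/100)$ with $x\in\Aa_R$. Choose a gauge $t$ on $4B$ and put
\[
T_A=\one_{4B}(tY_A^zt-Y_A)\one_{4B}.
\]
Then $K_A(x)=T_A(x,x)$, and $\|T_A\|\lesssim1$ by~\eqref{eq:block}. The sources cancel in the difference, so the range of $T_A$ is as in Lemma~\ref{lem:trace}(i). Suppose that $4B\subset\Lambda$, that $j$ and $\xi$ are supported in the interior of $4B$, and that $\nabla^*j=0$. Both $tY_A^zt$ and $Y_A$ send $j$ to $0$ and $A\nabla\xi$ to $\nabla\xi$. Hence
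\begin{equation}\label{eq:annih}
T_A(j-A\nabla\xi)=0.
\end{equation}
Equivalently, the rows of $T_A$ are gradients of $A^\top$-harmonic functions.

\begin{prop}\label{prop:kernel}
Let $A$ be admissible, let $\Ao$ be a constant admissible matrix, and put $a=A-\Ao$ and
\[
\delta_R=\sum\nolimits_{R'}\min(R/R',R'/R)^{2/5}\,\|a\|_{B(z,2R')}+(R/n)^{2/5}.
\]
Let $B$ be a Whitney square of scale $R$. Then:

\noindent(i) $\sum_{x\in\Aa_R}|K_A(x)|\lesssim1$ and $\|\one_{3B}T_A\|_\HS\lesssim1$.

\noindent(ii) For $1\le r\le R$ and $a^\sharp(x)=\max_{B(x,r)}|a|$,
\[
\|\one_{2B}(T_A-T_{\Ao})\one_{2B}\|_\HS\ \lesssim\ \delta_R+(R/r)^{1/20}\|a^\sharp\|_{B(z,3R)}.
\]

\noindent(iii) $\sum_{x\in\Aa_R}|K_A(x)-K_{\Ao}(x)|\lesssim\delta_R+\max_{B(z,4R)}|a|$.

\noindent The bounds on $K$ also hold for $R<10^4$.
\end{prop}
\begin{proof}
Item (i) follows from Lemma~\ref{lem:trace}(i), and it implies the other items when $R\ge n/20$. For (ii) we use the identity $Y_A-Y_{\Ao}=-Y_AaY_{\Ao}$ and its twisted analogue, and split $a$ according to its support.

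Consider the part $a'$ of $a$ supported in $\Aa_{R'}\smallsetminus3B$. If $R'\le n/10$, interior estimates bound $Y_{\Ao}\one_{2B}f$ pointwise on this set by its normalized $\ell^2$ norm on the adjacent annuli. Two applications of~\eqref{eq:block} give
\[
\|\one_{3B}Y_Aa'Y_{\Ao}\one_{2B}\|\lesssim\min(R/R',R'/R)^{2/5}\|a\|_{B(z,2R')}.
\]
If $R'>n/10$, then~\eqref{eq:block} alone gives the bound $(R/n)^{2/5}$. The twisted terms obey the same bounds. All these operators have $A$-harmonic range in $3B$, so Lemma~\ref{lem:trace}(i) turns these bounds into Hilbert--Schmidt bounds on $2B$. Their sum is $O(\delta_R)$.

The part $a'=a\one_{3B}$ contributes $-T_Aa'\,tY^z_{\Ao}t-Y_Aa'T_{\Ao}$. Cover $3B$ by squares of radius $r$, and apply~\eqref{eq:decay} to the rows of $T_A$ and to the columns of $T_{\Ao}$. Together with Lemma~\ref{lem:trace}(i) this gives
\[
\|\one_{2B}T_Aa'\|_\HS+\|a'T_{\Ao}\one_{2B}\|_\HS\lesssim(R/r)^{1/20}\|a^\sharp\|_{3B},
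\]
which proves (ii). Item (iii) follows from (ii) with $r=R$ and Lemma~\ref{lem:trace}(ii). For $R<10^4$ the annulus has $O(1)$ points, and the operator norm bounds suffice.
\end{proof}

\subsection{Constant coefficients}
Item (iii) below expresses the fact that the exponent does not depend on a constant anisotropy.

\begin{prop}\label{prop:const}
Let $A$ be constant and admissible, and write $\rho(x)=1+|x-z|$.

\noindent(i) $|\nabla^mK_A(x)|\lesssim\rho(x)^{-2-m}$ for $m\le3$ and $\rho(x)\le n/4$.

\noindent(ii) Let $K'_A$ be defined using a translate of $\Lambda_{n'}$, $n'\le n$, whose center is within $0.6n'$ of $z$. Then $|\nabla^m(K_A-K'_A)(x)|\lesssim(\rho(x)/n')^{2/5}\rho(x)^{-2-m}$ for $m\le1$ and $\rho(x)\le n'/4$.

\noindent(iii) $\big|\sum_{x\in B(z,R)}K_A(x)\big|\lesssim1$ for all $R$.
\end{prop}
\begin{proof}
Item (i) follows from interior estimates for $T_A(x,y)$ in both variables.

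For (ii) it likewise suffices to bound the operator norm of $T_A-T'_A$ at a scale $R\le n'/100$. Let $f$ be a unit vector field supported at this scale. The difference $v$ of the two twisted solutions is a harmonic spinor in $B(z,n'/3)$ that vanishes at $z$ and $z+e_1$. By~\eqref{eq:block}, its gradient has $\ell^2$ norm $O((n'/R)^{0.55})$ at scale $n'$. Multiplying $v$ by a cutoff gives an element of $\mathcal U^z$. By~\eqref{eq:poincare}, it solves the twisted equation with a vector field supported at scale $n'$ and of norm $O((n'/R)^{0.55})$. Another application of~\eqref{eq:block} bounds $\nabla_zv$ at scale $R$ by $(R/n')^{0.95-0.55}$. For the untwisted solutions, the interior gradient estimate gives the same bound.

By (ii) with $n'=R$ and Proposition~\ref{prop:kernel}(i), item (iii) reduces to the bound $\sum_x\tr(WK_A(x))=O(1)$, where the sum is over all $x$ and $W$ is a constant matrix. Let $S$ be the symmetric part of $A$. We check three kinds of $W$, which span all matrices with bounded coefficients.

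\emph{The matrix $W=A$.} Both $Y_AA$ and $Y_A^zA$ are projections of rank $|\Lambda|$, so the sum vanishes.

\emph{Antisymmetric $W$.} Put $(\star f)(x)=(-f_2(x-e_2),f_1(x-e_1))$. Then $\nabla^*\!\star\nabla=0$, so $Y_A\star Y_A=0$. Since $Y_A=Y_AAY_A$, this gives $\Tr(\star Y_A)=0$. Let $\star_z$ be the same operator with the additional factor $s(x-e_1)$ in the second component. The operator $\nabla_z^*\!\star_z\!\nabla_z$ involves only the vertices of the marked face. By~\eqref{eq:poincare}, it equals $\nabla_z^*M\nabla_z$ for a bounded operator $M$ supported near this face. As before, $\Tr(\star_zY_A^z)=\Tr(MY^z_A)=O(1)$. In $\Tr(\star_zY^z_A-\star Y_A)$, removing the shifts costs $O(\sum\rho^{-3})=O(1)$ in $B(z,n/4)$ by interior estimates, and $O(1)$ elsewhere by the trace norm bounds on $T_A$.

\emph{Symmetric $W$ with $\tr(S^{-1}W)=0$.} Write $K=K_A$ and consider the stress tensor $\Theta=(K+K^\top)S-\tr(SK)I$. In each variable, $T_A(x,y)$ is curl-free, and its product with $S$ is divergence-free up to second differences. The product rule therefore gives $\sum_j\nabla_j\Theta_{ij}=O(\rho^{-4})$ in $B(z,n/4)$. Let $M=\frac12WS^{-1}$, so that $\sum_{i,j}M_{ij}\Theta_{ij}=\tr(WK)$. Pair the divergence of $\Theta$ with the vector field $M(x-z)$, cut off at scale $n/10$, and sum by parts. The error is $O(\sum\rho^{-3})$, and the annuli with $R\asymp n$ contribute $O(1)$.
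\end{proof}

\section{Smoothing of the Tutte embedding}\label{sec:smooth}

Let $c$ be as in Theorem~\ref{thmas:F}. Let $A_0$ equal $A^c$ on $\Lambda_{0.7n}$ and $I$ elsewhere. By~\eqref{eq:DF} and Proposition~\ref{prop:kernel}(i),
\begin{equation}\label{eq:first}
F(A^c;z)=F(A_0;z)+O(\eps).
\end{equation}

\subsection{The embedding and its dual}
By the Lax--Milgram lemma there are $A_0$-harmonic functions $\zeta=(\zeta_1,\zeta_2)$ on $\ZZ^2$ such that the matrix $E=\nabla\zeta$, with columns $\nabla\zeta_i$, satisfies $E-I\in\ell^2$. The map $\zeta$ is the Tutte embedding of the network. The flux $J=A_0E$ satisfies $\nabla^*J=0$. Hence $J=\nabla^\perp\Psi$, where $\nabla^\perp=(\nabla_2^*,-\nabla_1^*)$ and $\Psi$ is the dual embedding up to a rotation.

\begin{lemma}\label{lem:E}
For every square $B$, including single points, $\avg E_B$ is invertible and $\|E\avg E_B^{-1}-I\|_B\lesssim\eps$.
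\end{lemma}
\begin{proof}
The bound $\|E\avg E_B^{-1}-I\|_B\le C_1\eps$ holds for all sufficiently large squares. Suppose that it holds for $B$, and normalize $\zeta$ so that $\avg E_B=I$. By~\eqref{eq:compare}, the field $E$ is within $O(\theta C_1\eps+\eps/\theta)$ of a constant in the norm $\|\cdot\|_{\theta B}$. Also $\avg E_{\theta B}=I+O(C_1\eps/\theta)$. Choosing $\theta$ small, then $C_1$ large, and then $\eps_0$ small, we obtain the same bound for $\theta B$.
\end{proof}

The next lemma compares the oscillation of an $A$-harmonic gradient, measured relative to the Tutte embedding, with the oscillation of a gradient for constant coefficients.

\begin{lemma}\label{lem:excess}
Let $A=I+O(\eps)$, and let $E$ be the gradient of a pair of $A$-harmonic functions for which the conclusion of Lemma~\ref{lem:E} holds. Let $\Ao=I+O(\eps)$ be constant, and write $B_\rho=B(x,\rho)$. Suppose that $u$ is $A$-harmonic and $\uo$ is $\Ao$-harmonic in $B_R$. Then, for $1\le r\le R/2$,
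\[
\big\|\big(\nabla u-E\avg E_{B_r}^{-1}\avg{\nabla u}_{B_r}\big)-\big(\nabla\uo-\avg{\nabla\uo}_{B_r}\big)\big\|_{B_r}
\lesssim(r/R)^{1/2}\big(\|\nabla u-\nabla\uo\|_{B_R}+\kappa\|\nabla\uo\|_{B_R}\big),
\]
where $\kappa=\|E\avg E_{B_R}^{-1}-I\|_{B_R}+\max_{r\le\rho\le R}\|A-\Ao\|_{B_\rho}$.
\end{lemma}
\begin{proof}
Put $h=\nabla\uo-\avg{\nabla\uo}_{B_r}$. Then $|h|\lesssim(\rho/R)\|\nabla\uo\|_{B_R}$ on $B_\rho$ for $r\le\rho\le R/2$. Let
\[
D(\rho)=\min\nolimits_p\|\nabla u-Ep-h\|_{B_\rho}.
\]
The choice $p=\avg E_{B_R}^{-1}\avg{\nabla\uo}_{B_r}$ gives $D(R)\lesssim\|\nabla u-\nabla\uo\|_{B_R}+\kappa\|\nabla\uo\|_{B_R}$. The minimizer $\nabla v=\nabla u-Ep-h$ at scale $\rho$ satisfies
\[
\nabla^*\nabla v=-\nabla^*\big((A-I)\nabla v+(A-\Ao)h\big).
\]
Apply~\eqref{eq:compare}, and replace $q$ by $E\avg E_{B_{\theta\rho}}^{-1}q$ at a cost $O(\eps D(\rho))$. For small $\theta$ and $\eps_0$ we get
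\[
D(\theta\rho)\le\theta^{1/2}D(\rho)+O\big(\kappa(\rho/R)\|\nabla\uo\|_{B_R}\big).
\]
Iteration bounds $D(r)$ by the required quantity. Since $\avg h_{B_r}=0$, the minimizing $p$ at scale $r$ satisfies $|\avg{\nabla u}_{B_r}-\avg E_{B_r}p|\le D(r)$. So it can be replaced by $\avg E_{B_r}^{-1}\avg{\nabla u}_{B_r}$.
\end{proof}

\subsection{Mollification and the Carleson estimate}
Let $h_k$ be even probability distributions on $\ZZ\cap(-2^k,2^k)$ with $|\nabla^mh_k|\lesssim2^{-k(m+1)}$ for $m\le10$. Put $\phi_k=h_k\otimes h_k$, so that $\phi_0$ is the unit mass at $0$. The function $h_{k+1}-h_k$ is the second difference of a finitely supported function. Hence
\begin{equation}\label{eq:psi}
\phi_{k+1}-\phi_k=\nabla_1\psi_k^1+\nabla_2\psi_k^2,
\end{equation}
where the $\psi_k^i$ have sum zero, are supported in $B(0,2^{k+2})$, and satisfy $|\nabla^m\psi^i_k|\lesssim2^{-k(m+1)}$. Define
\[
E_k=\phi_k*E,\qquad J_k=\phi_k*J,\qquad A_k=J_kE_k^{-1}.
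\]
For $0\le t\le1$ we interpolate $E_{k+t}$ and $J_{k+t}$ linearly and put $A_{k+t}=J_{k+t}E_{k+t}^{-1}$. Lemma~\ref{lem:E} shows that these inverses exist and that $A_{k+t}=I+O(\eps)$. Applied along a chain of squares, it also gives
\begin{equation}\label{eq:growth}
|E_l(x)E_{l'}(y)^{-1}|\lesssim2^{C\eps(m-k)}\qquad\text{if }k\le l,l'\le m\text{ and }|x-y|\le2^m.
\end{equation}
The columns of $E_{k+t}$ are gradients and those of $J_{k+t}$ are divergence-free. Moreover, $A_{k+t}=I$ at distance more than $2^{k+1}$ from $\Lambda_{0.7n}$. Thus $E_{k+t}$ is the gradient of the harmonic coordinates of $A_{k+t}$, and Lemmas~\ref{lem:E} and~\ref{lem:excess} apply to this pair.

Let $\Omega_k$ be the set of kernels $\omega$ supported in $B(0,10\cdot2^k)$ with $\sum\omega=0$ and $|\nabla\omega|\le2^{-3k}$. Put
\begin{align*}
\eta_k(x)&=\sup_{\omega\in\Omega_k}\big(|(\omega*E)(x)E_k(x)^{-1}|+|(\omega*J)(x)E_k(x)^{-1}|\big),\\
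b_k(x)^2&=\sum_{k\le l\le m}2^{-(m-k)/10}\,\|\eta_l\|^2_{B(x,2^m)}.
\end{align*}
By Lemma~\ref{lem:E} we have $\eta_k\lesssim\eps$ and $b_k\lesssim\eps$. Translating kernels shows that $\eta_k(x)\lesssim\eta_{k+1}(y)$ for $|x-y|\le2^{k+3}$. Consequently,
\begin{equation}\label{eq:slow}
\eta_k(y)\lesssim b_k(y)\asymp b_k(x)\ \text{ if }|x-y|\lesssim2^k,\qquad \eta_m(x)\lesssim2^{(m-k)/20}b_k(x)\ \text{ if }m\ge k.
\end{equation}

\begin{lemma}\label{lem:carleson}
For every dyadic square $Q$ of side $2^m$ we have $\sum_{k\le m}\sum_{x\in Q}b_k(x)^2\lesssim\eps^2|Q|$.
\end{lemma}
\begin{proof}
We first prove the estimate for $\eta_k$. We use the square function bound (cf.~\cite{Wil07})
\[
\textstyle\sum_k\big\|\sup_{\omega\in\Omega_k}|\omega*f|\big\|_{\ell^2}^2\lesssim\|f\|^2_{\ell^2}.
\]
It follows from $|\omega*f|\lesssim\sum_l2^{-|k-l|/2}Mf_l$, where the $f_l$ are the Littlewood--Paley pieces of $f$ and $M$ is the maximal operator.

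The quantities $\eta_k$ are unchanged if $E$ and $J$ are multiplied on the right by the same invertible matrix. So assume $\avg E_Q=I$. Then $f=(E-I,J-I)\one_{30Q}$ satisfies $\|f\|_{\ell^2}^2\lesssim\eps^2|Q|$. Consider the maximal dyadic squares $Q'\subset Q$ with $|\avg E_{Q'}-I|>\frac12$. Their total area is $O(\eps^2|Q|)\le\frac12|Q|$. If the dyadic square of side $2^k$ containing $x$ lies in none of them, then $|E_k(x)^{-1}|\lesssim1$. Such pairs $(x,k)$ contribute $O(\eps^2|Q|)$ by the square function bound. The remaining pairs are handled by induction on the size of the square.

Now insert the definition of $b_k$. The terms involving squares of radius at most $2^m$ contribute $O(\sum_{l\le m}\sum_{3Q}\eta_l^2)$. The other terms contribute $O(\eps^2|Q|)$, since $\eta_l\lesssim\eps$.
\end{proof}

\section{Exponential integrability of $F$: proof of Theorem~\ref{thmas:F}}\label{sec:exp}

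Let $k_*$ be the largest integer with $2^{k_*}\le10^{-8}n$. Fix $k<k_*$ and $t\in[0,1]$. In this section we abbreviate
\[
r=2^k,\qquad A=A_{k+t},\qquad E=E_{k+t},\qquad\Ao=A(z),\qquad\Eo=E(z),
\]
so that the original fields are $E_0$ and $J_0$. A dot denotes the derivative in $t$; thus $\dot A=(\dot J-A\dot E)E^{-1}$.

Let $\chi$ be a smooth cutoff at scale $n$ that equals $1$ on $B(0,n/20)$ and vanishes outside $B(0,n/10)$. For a constant admissible matrix $M$, let $\Kk_M$ be the product of $\chi$ with the kernel $K_M$ for the marked point $0$. Define, for all $z\in\ZZ^2$,
\begin{equation}\label{eq:L}
L_k(z)=\sum\nolimits_y\tr\big[(\dot J-\Ao\dot E)(z+y)\,\Eo^{-1}\,\Kk_{\Ao}(y)\big].
\end{equation}

\subsection{Freezing the coefficients}

\begin{prop}\label{prop:freeze}
For $z\in\Lambda_{0.6n}$ we have $DF(A)\dot A=L_k(z)+O\big(b_k(z)^2+\eps(r/n)^{2/5}\big)$.
\end{prop}
\begin{proof}
Write $b=b_k(z)$, and call a quantity \emph{negligible} if it is $O(b^2+\eps(r/n)^{2/5})$.

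\smallskip\noindent\emph{Step 1: deviation from the frozen medium.} Put
\[
d(x)=\max_{y\in B(x,4r)}\big(|A(y)-\Ao|+|E(y)\Eo^{-1}-I|\big).
\]
Let $x\in B(z,2^m)$ with $m\ge k$. Compare the mollified fields at $x$ on the scales $k,\dots,m$, then move to $z$ on scale $m$, and then return to scale $k$. By~\eqref{eq:growth}, this gives $d(x)\lesssim2^{C\eps(m-k)}\sum_{l=k}^m(\eta_l(x)+\eta_l(z))$. Hence
\begin{equation}\label{eq:d}
\|d\|_{B(z,R)}\lesssim(R/r)^{1/10}b\qquad\text{for }R\ge r.
\end{equation}
For $|x-z|\lesssim r$ we have $|A(x)-\Ao|+|E(x)\Eo^{-1}-I|\lesssim b|x-z|/r$. The quantity $\delta_R$ of Proposition~\ref{prop:kernel} therefore satisfies
\begin{equation}\label{eq:delta}
\delta_R\lesssim\min\{(R/r)^{2/5},(R/r)^{1/10}\}\,b+(R/n)^{2/5}.
\end{equation}

\smallskip\noindent\emph{Step 2: localization.} We have $\dot E=\nabla\xi$ and $\dot J=\nabla^\perp\sigma$, where $\xi$ and $\sigma$ are the convolutions of $\zeta$ and $\Psi$ with $\phi_{k+1}-\phi_k$. By~\eqref{eq:psi}, both $\xi(y)E(x)^{-1}$ and $\sigma(y)E(x)^{-1}$ are $O(r\eta_k(x))$ for $|y-x|\le4r$. For a cutoff function $\theta$ put
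\[
W[\theta]=\big(\nabla^\perp(\theta\sigma)-A\nabla(\theta\xi)\big)E^{-1},\qquad
\Wo[\theta]=\big(\nabla^\perp(\theta\sigma)-\Ao\nabla(\theta\xi)\big)\Eo^{-1}.
\]
These expressions are linear in $\theta$, and $W[\theta]=\theta\dot A+O(\eps r\max|\nabla\theta|)$.

Write $1=\chi_z+\chi'+\chi''$ with gradients $O(1/n)$, where $\chi_z=\chi(\cdot-z)$, the function $\chi'$ is supported in $\Lambda_{0.9n}$, and $\chi''$ vanishes on $\Lambda_{0.8n}$. Since $\chi''\dot A=0$, Proposition~\ref{prop:kernel}(i) gives $DF(A)W[\chi'']=O(\eps r/n)$.

Let $Q$ run over the squares $B(x_Q,2r)$ with $x_Q\in r\ZZ^2$. Let $(\theta_Q)$ be a partition of unity with $\theta_Q$ supported in $B(x_Q,r)$ and $|\nabla\theta_Q|\lesssim1/r$. Call $Q$ \emph{near} if $|x_Q-z|\le10^5r$, and \emph{far} otherwise.

\smallskip\noindent\emph{Step 3: near squares.} Let $\theta$ be the sum of $\theta_Q$ over the near squares. Then $|W[\theta]|\lesssim b$ and $|W[\theta]-\Wo[\theta]|(x)\lesssim b^2|x-z|/r$. By Proposition~\ref{prop:kernel}(i),(iii) and~\eqref{eq:delta},
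\[
|DF(A)W[\theta]-DF(\Ao)\Wo[\theta]|\ \lesssim\ \sum_{R\lesssim r}\big(b\,\delta_R+b^2R/r\big),
\]
which is negligible.

\smallskip\noindent\emph{Step 4: far squares.} Let $Q$ be far, with $x_Q\in\Aa_R$, and put $W_Q=W[\chi_z\theta_Q]$ and $W_{\circ Q}=\Wo[\chi_z\theta_Q]$. These fields are supported in $Q$, and
\[
|W_Q|\lesssim\eta_k(x_Q),\qquad|W_Q-W_{\circ Q}|\lesssim\eta_k(x_Q)d(x_Q).
\]
For $x\in2Q$ and $y\in Q$ define
\begin{align*}
P(x,y)&=T_A(x,y)-E(x)\avg E_{2Q}^{-1}\avg{T_A(\cdot,y)}_{2Q},\\
\Po(x,y)&=T_{\Ao}(x,y)-\avg{T_{\Ao}(\cdot,y)}_{2Q}.
\end{align*}
The columns of $W_QE$ have the form $j-A\nabla\xi$ appearing in~\eqref{eq:annih}, and the columns of $W_{\circ Q}$ have the same form with $\Ao$. So the subtracted terms do not contribute to~\eqref{eq:DF}:
\[
DF(A)W_Q=\sum\nolimits_y\tr\big(W_Q(y)P(y,y)\big),\qquad DF(\Ao)W_{\circ Q}=\sum\nolimits_y\tr\big(W_{\circ Q}(y)\Po(y,y)\big).
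\]
Interior estimates give $|\Po(x,y)|\lesssim rR^{-3}$, and hence $\|\Po\|\lesssim(r/R)^3$. Apply Lemma~\ref{lem:excess} to each pair of columns of $T_A$ and $T_{\Ao}$, with the squares $2Q\subset B_Q=B(x_Q,R/100)$. Let $\kappa_Q$ be the corresponding value of $\kappa$, and put $m_Q=\|\one_{B_Q}(T_A-T_{\Ao})\one_Q\|_\HS$. Passing to unnormalized norms produces a factor $r/R$, and $\|\one_{B_Q}T_{\Ao}\one_Q\|_\HS\lesssim r/R$. Therefore
\[
\|P-\Po\|_\HS\lesssim(r/R)^{3/2}\big(m_Q+\kappa_Q\,r/R\big).
\]
The columns of $P$ and $\Po$ are harmonic gradients on $2Q$ for $A$ and $\Ao$, respectively. Lemma~\ref{lem:trace}(ii) thus yields
\begin{equation}\label{eq:oneQ}
|DF(A)W_Q-DF(\Ao)W_{\circ Q}|\lesssim\eta_k(x_Q)\Big[(r/R)^{3/2}m_Q+(r/R)^{5/2}\big(\kappa_Q+d(x_Q)\big)\Big].
\end{equation}

There are $\asymp(R/r)^2$ squares with $x_Q\in\Aa_R$. Over these squares we have the following three bounds.
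\begin{itemize}
\item The root mean square of $\eta_k(x_Q)$ is $O(\min\{\eps,(R/r)^{1/20}b\})$, by the definition of $b$.
\item The root mean square of $\kappa_Q+d(x_Q)$ is $O((R/r)^{3/20}b)$. This follows from~\eqref{eq:d} and~\eqref{eq:growth}, after bounding the maximum in $\kappa_Q$ by a sum over dyadic radii.
\item $(\sum_Qm_Q^2)^{1/2}\lesssim(R/r)^{3/20}b+(R/n)^{2/5}$. This follows from Proposition~\ref{prop:kernel}(ii), \eqref{eq:d} and~\eqref{eq:delta}, after covering $\Aa_R$ by $O(1)$ Whitney squares.
\end{itemize}
By the Cauchy--Schwarz inequality, the sum of~\eqref{eq:oneQ} over all far squares is at most a constant times
\[
\sum_{R\ge r}(r/R)^{1/2}\big[(R/r)^{1/5}b^2+\eps(R/n)^{2/5}\big],
\]
which is negligible.

We treat $\chi'$ in the same way, but without comparing to $\Ao$. Here $R\asymp n$. Lemma~\ref{lem:excess} with $\uo=0$, Lemma~\ref{lem:trace}(i) and Proposition~\ref{prop:kernel}(i) give
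\[
|DF(A)W[\chi']|\lesssim\eps(r/n)^{3/2}\sum\nolimits_Q\|\one_{B_Q}T_A\one_Q\|_\HS\lesssim\eps(r/n)^{1/2}.
\]

\smallskip\noindent\emph{Step 5: recentering.} We have shown that $DF(A)\dot A-DF(\Ao)\Wo[\chi_z]$ is negligible. In $DF(\Ao)\Wo[\chi_z]$, replace $K_{\Ao}$ by the translate of the kernel for the marked point $0$. Proposition~\ref{prop:const}(ii) bounds the difference of the two kernels. The annuli with $R\le r$ contribute an error $O(\eps(r/n)^{2/5})$. On the other annuli we sum by parts and use that $\xi\Eo^{-1}$ and $\sigma\Eo^{-1}$ are $O(\eps r(R/r)^{C\eps})$ on $\Aa_R$. The error is
\[
\lesssim\ \eps\sum\nolimits_{R\ge r}(r/R)^{1-C\eps}(R/n)^{2/5}\ \lesssim\ \eps(r/n)^{2/5}.
\]
Finally, the terms of $\Wo[\chi_z]$ containing $\nabla\chi_z$ contribute $O(\eps(r/n)^{1-C\eps})$. What remains is $L_k(z)$.
\end{proof}

\subsection{The linear term}

\begin{lemma}\label{lem:div}
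There is a vector field $V_k$ on $\ZZ^2$ such that $L_k=\dv V_k+O(b_k^2)$ and $|\nabla^mV_k|\lesssim r^{1-m}b_k$ for $m=0,1,2$. Here $\dv V=\nabla_1V^1+\nabla_2V^2$.
\end{lemma}
\begin{proof}
For constant matrices $M$ and $G$, with $M$ admissible, put
\[
V^i(x;M,G)=\sum\nolimits_y\tr\big[(\psi_k^i*J_0-M\,\psi_k^i*E_0)(x+y)\,G\,\Kk_M(y)\big].
\]
By~\eqref{eq:psi} and~\eqref{eq:L}, $L_k(z)$ is the divergence of $x\mapsto V(x;\Ao,\Eo^{-1})$ at $x=z$.

Split $\Kk_M$ smoothly into a piece supported in $B(0,2r)$ and pieces at dyadic scales $R=2^l>r$. Let $m\le2$, and convolve the reflection of each piece with $r^{m-1}\nabla^m\psi_k^i$. For the first piece the result is a bounded multiple of a kernel in $\Omega_k$, by Proposition~\ref{prop:const}(i),(iii) and the smoothness of $\psi_k^i$. For the piece at scale $R$ the result is $O(r/R)$ times a kernel in $\Omega_l$, because $\psi_k^i$ has sum zero. By~\eqref{eq:growth} and~\eqref{eq:slow}, for $|x-z|\lesssim r$,
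\[
|\nabla_x^mV(x;M,G)|\ \lesssim\ r^{1-m}|\Eo G|\sum_{l\ge k}2^{-(1-C\eps)(l-k)}\eta_l(x)\ \lesssim\ r^{1-m}|\Eo G|\,b_k(z).
\]
The function $V$ is linear in $G$ and holomorphic in $M$, so its derivatives in $M$ near $\Ao$ obey the same bound.

Now set $V_k(x)=V(x;A(x),E(x)^{-1})$. Near $z$, the differences of order $m=1,2$ of $A(x)$ and of $\Eo E(x)^{-1}$ are $O(r^{-m}b_k(z))$. Both assertions follow from the chain rule.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmas:F}]
The field $W=A_{k_*}-I$ satisfies $|W|+n|\nabla W|\lesssim\eps$. For $A=I+tW$ and $\Ao=A(z)$ write
\[
DF(A)W=\sum\tr\big(W(K_A-K_{\Ao})\big)+\sum\tr\big((W-W(z))K_{\Ao}\big)+\tr\Big(W(z)\sum K_{\Ao}\Big).
\]
Each term is $O(\eps)$, by Proposition~\ref{prop:kernel}(iii), Proposition~\ref{prop:kernel}(i) and Proposition~\ref{prop:const}(iii), respectively. Hence $F(A_{k_*};z)=O(\eps)$. Combining this with~\eqref{eq:first}, Proposition~\ref{prop:freeze} and Lemma~\ref{lem:div}, we obtain
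\begin{equation}\label{eq:sum}
F(A^c;z)=-\int_0^1\sum_{k<k_*}\dv V_k(z)\,dt+O\Big(\eps+\sum_{k<k_*}b_k(z)^2\Big).
\end{equation}

By~\eqref{eq:slow}, $b_k$ is comparable to a function that is constant on the dyadic squares of side $2^k$. Lemma~\ref{lem:carleson} shows that the sum of the squares of these functions has dyadic BMO norm $O(\eps^2)$, and mean $O(\eps^2)$ on each dyadic square of side $2^{k_*}$.

Next fix $t$, and let $Q$ be a dyadic square of side $2^m$ with $m\le k_*$. The sum of $\dv V_k$ over $k\ge m$ has oscillation $O(\eps)$ on $Q$, since $|\nabla^2V_k|\lesssim\eps2^{-k}$. For $k<m$ put $f_k=\dv(\theta V_k)$, where $\theta$ is a smooth cutoff supported in $5Q$ and equal to $1$ on a neighborhood of $Q$. For $k\le l<m$, summation by parts gives
\[
\Big|\sum f_kf_l\Big|\lesssim\|\theta V_k\|_{\ell^2}\|\nabla f_l\|_{\ell^2}\lesssim2^{k-l}\|b_k\|_{\ell^2(9Q)}\|b_l\|_{\ell^2(9Q)}.
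\]
Hence $\|\sum_{k<m}f_k\|_Q\lesssim\eps$ by Lemma~\ref{lem:carleson}. So $\sum_{k<k_*}\dv V_k$ has dyadic BMO norm $O(\eps)$, and mean $O(\eps)$ on each dyadic square of side $2^{k_*}$.

The set $\Lambda_{0.6n}$ is covered by $O(1)$ such squares. The theorem follows from~\eqref{eq:sum}, the John--Nirenberg inequality, and Jensen's inequality in $t$.
\end{proof}

\section{Proofs of Theorems~\ref{thma:escape}, \ref{thma:length} and~\ref{thma:point}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thma:escape}]
Sum the weights~\eqref{eq:weight} over all simple paths $\gamma$ through $x$, and split each $\gamma$ at $x$. The reversal of the first part receives the law of $\LE(X)$. Given this part, the sum over the second part equals $\pi(x)$ times the probability that $X'$ avoids it. Since $\gamma$ uses two edges at $x$,
\begin{equation}\label{eq:EsN}
\pi(x)\Es_n(x)=\tfrac12\sum\nolimits_{e\ni x}N_e .
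\end{equation}
By Lemma~\ref{lem:plucker} and~\eqref{eq:NF}, we have $|\log(n^{3/4}\Es_n(x))|\le C+3\max|F|$, where the maximum is over the four edges at $x$ and the finitely many separated pairs of bumps. It remains to apply Theorem~\ref{thmas:F}, with $\eps_0\le\kappa_0/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thma:length}]
We use the Harnack inequality and Gaussian bounds for uniformly elliptic conductances~\cite{Del99}. They imply that the left-to-right excursions have total weight $\asymp1$. Therefore $\EE|\gamma_n|\asymp\sum_eN_e^{\mathrm{lr}}$, where $N_e^{\mathrm{lr}}$ is the sum of $N_e(a,b)$ over $a$ on the left side and $b$ on the right side.

For the lower bound, choose bumps that meet $\partial\Lambda$ only in the left and in the right side, respectively. Then~\eqref{eq:NF} and Theorem~\ref{thmas:F} give $\sum_eN_e^{\mathrm{lr}}\gtrsim n^{5/4}$.

For the upper bound we must also treat edges near the boundary. Those within bounded distance of it contribute $O(n)$. Cover the remaining vertices by Whitney squares $x+\Lambda_{m/2}$, where $\Lambda'=x+\Lambda_m\subset\Lambda$ and $m\asymp\mathrm{dist}(x,\partial\Lambda)$. We need $O(n/m)$ squares for each dyadic $m$. Let $e$ have an endpoint in $x+\Lambda_{m/2}$, and mark quantities computed in $\Lambda'$ by a prime.

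By Lemma~\ref{lem:formula}, $N_e^{\mathrm{lr}}=c_e\tau|w(\one_{\mathrm{left}})\wedge w(\one_{\mathrm{right}})|$. The two spinors involved are bounded by $1$. So each of the two vectors is a combination of the $w'(\one_a)$, $a\in\partial\Lambda'$, with coefficients in $[-1,1]$. Applying Lemma~\ref{lem:formula} in $\Lambda'$ gives $N_e^{\mathrm{lr}}\le(\tau/\tau')N'_e$. The same argument works for vertical edges, after the boundary data are multiplied by a gauge.

We claim that $\tau/\tau'\lesssim1$. Expanding the determinants shows that $\log(\tau/\tau')$ is twice the random walk loop measure of the loops in $\Lambda$ that leave $\Lambda'$ and wind an odd number of times around the marked face. Such a loop has diameter at least $m/3$ and meets a shortest segment from this face to $\partial\Lambda$. It therefore visits one of $O(1)$ squares $B$ of radius $m/100$ and also leaves $3B$. The measure of the loops that do so is $\sum_{j\ge1}\Tr H^j/j$. Here $H(y,y')$, for $y,y'\in B$, is the probability that the walk from $y$ leaves $3B$ and then reenters $B$ at $y'$, without leaving $\Lambda$. As $\partial\Lambda$ is at distance $O(m)$, the row sums of $H$ are at most an absolute constant $q<1$. The Harnack inequality for the unkilled walk gives $H(y,\cdot)\lesssim\nu$ for a single probability measure $\nu$. Hence $\Tr H^j\lesssim q^{j-1}$, and the claim follows.

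By~\eqref{eq:EsN} and Theorem~\ref{thma:escape} with $p=1$, applied in $\Lambda'$, each Whitney square contributes $O(m^{5/4})$. The total is $\lesssim\sum_m(n/m)m^{5/4}\lesssim n^{5/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thma:point}]
By Proposition~\ref{prop:kernel}(i), we have $F(A;z)=O(\log n)$ for all admissible $A$. Cauchy's estimate gives
\begin{equation}\label{eq:taylor}
F(A^c;z)=\sum\nolimits_x\tr\big((A^c(x)-I)K_I(x)\big)+O(\eps^2\log n).
\end{equation}
We compute the limit of $R^2K_I(z+Rx)$ as $R\to\infty$ and $n/R\to\infty$. Identify vectors with complex numbers, and let $f$ be a smooth vector field supported in a small disc away from $0$. By~\eqref{eq:block}, the rescaled twisted solutions have subsequential limits. Each limit is a real spinor $u$ on the punctured plane with $\dv(\nabla u-f)=0$ and $|u(x)|=O(|x|^{3/4})$. As in the proof of Proposition~\ref{prop:weighted}, such a spinor is unique. It is given by
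\[
\partial u(x)=\frac{\overline{f(x)}}4-\frac1{4\pi}\,\mathrm{p.v.}\!\int\frac{\varkappa(x/y)}{(x-y)^2}f(y)\,d^2y,\qquad\varkappa(s)=\frac{3s^{1/2}-s^{3/2}}2 .
\]
Indeed, $\varkappa(1)=1$ and $\varkappa'(1)=0$, so this expression differs from the untwisted solution by a function that is holomorphic near the support of $f$. It also has the required growth at $0$ and at infinity. The untwisted solutions converge to the same expression with $\varkappa\equiv1$.

The rescaled kernels $T_I$ are equicontinuous, so they converge locally uniformly. Since $\varkappa''(1)=-\frac34$, we obtain
\[
R^2K_I(z+Rx)_{11}\to\frac3{16\pi}\,\mathrm{Re}\,x^{-2},\qquad R^2K_I(z+Rx)_{22}\to-\frac3{16\pi}\,\mathrm{Re}\,x^{-2}.
\]
These limits do not depend on the bumps. Exchanging the coordinates shows that they are the same for vertical edges. The sum in~\eqref{eq:taylor} is therefore
\[
\Big(\frac{3\eps}{16\pi}\int_0^{2\pi}\cos^22\vartheta\,d\vartheta+o(1)\Big)\log n=\Big(\frac{3\eps}{16}+o(1)\Big)\log n
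\]
for each of the four edges at $0$ and each separated pair of bumps. We conclude by~\eqref{eq:NF}, Lemma~\ref{lem:plucker} and~\eqref{eq:EsN}.
\end{proof}

\end{document}
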